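\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Lie}{\mathcal{L}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem*{Thm*}{Theorem}
\numberwithin{equation}{section}

\title{Zero-free discs for unitary matrix integrals
and the radius of convergence of the limiting Itzykson--Zuber free energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the integrals $\int_{\mathbb U_d^k}e^{zd^2V}dU_1\cdots dU_k$, where $V$ is a polynomial with complex coefficients in normalized traces of words in the $U_i^{\pm1}$ and in bounded constant matrices. We prove that they have no zero in an explicit disc independent of $d$. Hence the free energy, known by a theorem of Collins to converge as a power series, converges uniformly near $0$. It also has an expansion to all orders in $d^{-2}$ with an explicit remainder.

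We then consider the Itzykson--Zuber integral with spectra in the unit disc. We show that the limiting series and all its corrections converge for $|z|<1/4$, and that the constant $1/4$ is optimal.
\end{abstract}

\section{Introduction}

This paper grows out of a theorem of Collins \cite{Co}. Let $U_1,\dots,U_k$ be independent Haar distributed elements of $\mathbb U_d$, let $W$ be a family of constant $d\times d$ matrices of norm at most $1$, and write $\tr=d^{-1}\Tr$. A \emph{monomial} is a product $T=\prod_j\tr w_j$, where the $w_j$ are words in the $U_i^{\pm1}$ and in $W$. Its \emph{length} $|T|$ is its total number of unitary letters. A \emph{potential of degree $\ell\geq1$} is a finite sum
\[
V=\sum_Tc_TT,\qquad c_T\in\mathbb C,\quad |T|\le\ell,\quad \sum_T|c_T|\le1 .
\]
Every polynomial in traces of the unitaries and of uniformly bounded matrices has this form after rescaling. Put
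\[
Z_d(z)=E\,e^{zd^2V},\qquad F_d(z)=d^{-2}\log Z_d(z).
\]
Collins proved that if $W$ has a limit distribution, then each Taylor coefficient of $F_d$ converges as $d\to\infty$. He computed the limit in the Itzykson--Zuber (IZ) case $V=\tr(XUYU^*)$, and asked whether the convergence is locally uniform in $z$.

When $zV$ is real, much is known. The IZ limit exists by the work of Guionnet and Zeitouni \cite{GZ}. For general small real potentials, Collins, Guionnet and Maurel-Segala \cite{CGM} identified the limit with the sum of the series. Guionnet and Novak \cite{GN} and Buc-d'Alch\'e \cite{Bu} obtained the expansion to all orders. These proofs need $e^{zd^2V}$ to be positive, and the recent extension to smooth potentials in \cite{CN} is at the level of formal series.

For complex $z$ the difficulty is that the zeros of $Z_d$ might approach $0$. Novak \cite{No} excludes this for two integrals with character expansions, the IZ and the Br\'ezin--Gross--Witten integrals, on a disc of unspecified radius $\varepsilon<2/27$. Our first result, Theorem \ref{main} and Corollary \ref{conv}, covers every potential.

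\begin{Thm*}
For every potential of degree $\ell$ and every $d$, one has $Z_d(z)\neq0$ for $|z|\le(128k\ell^2)^{-1}$. If $W$ has a limit distribution, $F_d$ converges locally uniformly inside this disc. On a smaller disc, depending only on $k$ and $\ell$, one has for all $d$ and all $G\geq1$
\[
\Big|F_d(z)-\sum_{g<G}d^{-2g}F^{(g)}(z)\Big|\le3\,(2G)!\,(40\ell/d)^{2G},
\]
where the $F^{(g)}$ are holomorphic and depend on $W$ only through its joint moments.
\end{Thm*}

Unlike Collins's formal statement, this uses a bound on the norms of the constant matrices. The absence of zeros comes from a maximum principle for the heat flow, which is the subject of Section \ref{s2}. The theorem is proved in Section \ref{s3}.

In Section \ref{s4} we look for the best radius in the IZ case, for spectra in the closed unit disc. Goulden, Guay-Paquet and Novak \cite{GGN} showed that the limiting series converges for $|z|<1/54$. Theorem \ref{radius} gives the exact value.

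\begin{Thm*}
For spectra in the closed unit disc, all the series $F^{(g)}$ of the IZ integral converge for $|z|<1/4$, and $|\partial_zF^{(0)}|\le1$ there. The constant $1/4$ cannot be increased, even for Hermitian matrices with eigenvalues $\pm1$.
\end{Thm*}

It follows that the largest disc free of zeros for all these IZ integrals has, for large $d$, a radius between $1/(16e)$ and $1/4+o(1)$. We obtain the sharp zero-free radius when one matrix has rank one (Proposition \ref{rankone}), but not in general.

\section{A maximum principle on the complexified group}\label{s2}

Let $\Gamma=SU_d^k$ and
\[
\Omega_r=\{g\in GL_d(\mathbb C)^k:\ \|g_i\|\le e^r,\ \|g_i^{-1}\|\le e^r\text{ for all }i\}.
\]
This set is compact and stable under multiplication by $\Gamma$. For $A\in\mathfrak{sl}_d(\mathbb C)^k$ and a holomorphic function $\phi$, put $\Lie_A\phi(g)=\partial_s\phi(ge^{sA})|_{s=0}$. The gradient $D\phi\in\mathfrak{sl}_d(\mathbb C)^k$ is defined by $\Lie_A\phi=\sum_i\tr(A_iD_i\phi)$. We measure it in operator norm: $\|D\phi\|=\max_i\|D_i\phi\|$.

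\begin{Thm}\label{heat}
Let $V$ be holomorphic on $GL_d(\mathbb C)^k$, with $\|DV\|\le\varepsilon$ on $\Omega_r$. If $0\le r'<r-4\varepsilon$, then
\[
\int_\Gamma e^{d^2V(gh)}\,dh\neq0\qquad\text{for all }g\in\Omega_{r'} .
\]
\end{Thm}

The hypothesis involves neither $d$ nor $k$. Here is a first consequence.

\begin{Cor}\label{izzero}
If the spectra of $X$ and $Y$ lie in the closed unit disc, then $E\,e^{zd\Tr(XUYU^*)}\neq0$ for $|z|<1/(16e)$.
\end{Cor}

\begin{proof}
The integral depends only on the eigenvalues, so we take $X,Y$ diagonal. It is unchanged if $\mathbb U_d$ is replaced by $SU_d$. For $V(g)=z\tr(XgYg^{-1})$ one has $DV=z[Y,g^{-1}Xg]$, whose norm is at most $2e|z|$ on $\Omega_{1/2}$. Apply Theorem \ref{heat} with $r'=0$.
\end{proof}

To prove the theorem we follow the logarithm of the heat flow, that is, the Polchinski equation (see \cite{BBD}), and use the curvature argument of Bakry and \'Emery \cite{BE}. Curvature was used for real lattice gauge models in \cite{SZZ}. Here it is applied in operator norm, on a complex domain that shrinks with time.

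Let $(E_a)$ be an orthonormal basis of $\mathfrak{su}_d^k$ for the scalar product $-d\sum_i\Tr(A_iB_i)$, and let $\Delta=\sum_a\Lie_{E_a}^2$. This operator commutes with every $\Lie_A$, and
\begin{equation}\label{cas}
\sum_a[E_a,[E_a,A]]=-2A,\qquad d^2\sum_a(\Lie_{E_a}u)^2=-\sum_i\tr(D_iu)^2 .
\end{equation}

\begin{Lem}\label{curv}
Let $u$ be holomorphic near $g$. If $(h,h')\mapsto\re\Lie_{hAh^{-1}}u(gh')$ has a local maximum at the identity of $\Gamma^2$, then
\[
\re\Lie_A\Delta u(g)\le-\tfrac12\re\Lie_Au(g).
\]
\end{Lem}

\begin{proof}
For $E=E_a$ let
\[
\chi_a(s)=\partial_\sigma u(ge^{sE/2}e^{\sigma A}e^{sE/2})|_{\sigma=0}=\Lie_{e^{-sE/2}Ae^{sE/2}}u(ge^{sE}).
\]
By hypothesis $\re\chi_a''(0)\le0$. On the other hand
\begin{align*}
\chi_a''(0)&=\tfrac14(\Lie_E^2\Lie_A+2\Lie_E\Lie_A\Lie_E+\Lie_A\Lie_E^2)u\\
&=\tfrac12(\Lie_E^2\Lie_A+\Lie_A\Lie_E^2)u-\tfrac14\Lie_{[E,[E,A]]}u .
\end{align*}
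By \eqref{cas}, the sum over $a$ is $\Lie_A\Delta u+\frac12\Lie_Au$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{heat}]
We may assume $d\geq2$. Let $p_t$ be the heat kernel of $\Delta$ on $\Gamma$ and
\[
Z_t(g)=\int_\Gamma e^{d^2V(gh)}p_t(h)\,dh .
\]
This function is holomorphic in $g$ and solves $\partial_tZ=\Delta Z$. Where it does not vanish, any local determination $u=d^{-2}\log Z$ solves $\partial_tu=\Delta u-\sum_i\tr(D_iu)^2$.

Apply $\Lie_A$ to this equation at a point where $Du=B$. The quadratic term gives $-2\Lie_A\Lie_Bu$, with $B$ held constant. At that point $\Lie_{[A,B]}u=\sum_i\tr([A_i,B_i]B_i)=0$, so
\begin{equation}\label{burgers}
(\partial_t+2\Lie_B)\Lie_Au=\Lie_A\Delta u .
\end{equation}

Choose $\varepsilon'>\varepsilon$ and $0<\gamma<1/2$ with $r-2\varepsilon'/\gamma>r'$. Put $\beta(t)=\varepsilon'e^{-\gamma t}$ and $r(t)=r-2\int_0^t\beta$, so that $r(t)>r'$. We claim that for all $t\geq0$
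\begin{equation}\label{claim}
Z_t\neq0\quad\text{and}\quad\|Du_t\|<\beta(t)\qquad\text{on }\Omega_{r(t)} .
\end{equation}
As long as this holds, integration along a geodesic of $\Gamma$ gives
\begin{equation}\label{osc}
Z_t(gh)=Z_t(g)e^{\theta},\quad|\theta|\le C\beta(t)\qquad(g\in\Omega_{r(t)},\ h\in\Gamma),
\end{equation}
with $C$ depending only on $d$ and $k$.

The claim holds at $t=0$. If it fails, then by compactness it fails at a first time $t_0>0$. Suppose $Z_{t_0}(g)=0$ for some $g\in\Omega_{r(t_0)}$. Letting $t\uparrow t_0$ in \eqref{osc} shows that $Z_{t_0}$ vanishes on $g\Gamma$. This is impossible, since the heat semigroup on $\Gamma$ is injective. So $Z_{t_0}$ has no zero on $\Omega_{r(t_0)}$, and the maximum of $\|Du_{t_0}\|$ on this set equals $\beta(t_0)$.

Let $\mathcal A$ be the set of $k$-tuples with a single nonzero entry, of the form $d\,\xi\eta^*-(\eta^*\xi)I$ with unit vectors $\xi,\eta$. This set is stable under conjugation by $\Gamma$, and $\|Du\|=\max_{A\in\mathcal A}\re\Lie_Au$. Choose $g\in\Omega_{r(t_0)}$ and $A\in\mathcal A$ with $\re\Lie_Au_{t_0}(g)=\beta(t_0)$, and let $B=Du_{t_0}(g)$.

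For $t<t_0$, the point $g(t)=ge^{2(t-t_0)B}$ belongs to $\Omega_{r(t)}$, because $2(t_0-t)\|B\|\le r(t)-r(t_0)$. Hence $\chi(t)=\re\Lie_Au_t(g(t))$ is smaller than $\beta(t)$ for $t<t_0$, with equality at $t_0$. This gives $\chi'(t_0)\geq-\gamma\beta(t_0)$. But \eqref{burgers} and Lemma \ref{curv} give $\chi'(t_0)\le-\beta(t_0)/2$. This contradiction proves \eqref{claim}.

Finally let $g\in\Omega_{r'}$ and take $t$ so large that $C\beta(t)<1$. By \eqref{osc}, the values of $Z_t$ on $g\Gamma$ lie in an open half-plane whose boundary contains $0$. Their Haar mean is therefore nonzero, and this mean does not depend on $t$.
\end{proof}

\section{Large dimension behaviour for a complex potential}\label{s3}

Write $F_d(z)=\sum_{q\geq1}a_q^dz^q$, so that $q!\,d^2a_q^d$ is the classical cumulant $C_q(d^2V)$. Put
\[
\rho_0=\frac1{128k\ell^2},\qquad\Lambda=\max(\rho_0^{-1},\,4\ell\,40^\ell).
\]

\begin{Thm}\label{main}
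Let $V$ be a potential of degree $\ell$.
\begin{itemize}
\item[(i)] For all $d$ and $|z|\le\rho_0$ one has $Z_d(z)\neq0$. Moreover $|a_q^d|\le2\rho_0^{1-q}$.
\item[(ii)] There are holomorphic functions $F^{(g)}$ on $|z|<1/\Lambda$, depending on $d$ and $W$ only through the normalized traces of words in $W$, such that for all $d,G\geq1$ and $|z|\le e^{-2}/\Lambda$,
\[
\Big|F_d(z)-\sum_{g<G}d^{-2g}F^{(g)}(z)\Big|\le3\,(2G)!\,(40\ell/d)^{2G}.
\]
\end{itemize}
\end{Thm}

Taking $G$ proportional to $d$ makes the error exponentially small. Before the proof, we show that both parts of the convergence theorem of \cite[Section 4]{Co} hold in the analytic sense.

\begin{Cor}\label{conv}
Assume that $W$ has a limit distribution. Then $F_d$ converges locally uniformly on $|z|<\rho_0$. So does
\[
R_d(z)=\frac{E\exp(zB+zd^2A)}{E\exp(zd^2A)}
\]
whenever $2A$ and $2B$ are potentials of degree $\ell$.
\end{Cor}

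\begin{proof}
The Taylor coefficients converge by \cite{Co}, so by Vitali's theorem we only need local bounds. For $F_d$ they follow from (i). Let $F_d(z,t)$ be the free energy of the potential $A+tB$, $|t|\le1$. It obeys the same bounds, and $\log R_d=d^2(F_d(z,d^{-2})-F_d(z,0))$ is locally bounded by the Schwarz lemma in $t$.
\end{proof}

\subsection{Absence of zeros}

\begin{proof}[Proof of Theorem \ref{main} (i)]
Extend $V$ holomorphically to $GL_d(\mathbb C)^k$, and take $r=1/\ell$, $r'=r/2$. The gradient of a monomial is the traceless part of a sum of at most $\ell$ matrices, each of norm at most $e$ on $\Omega_r$. Hence $\|DV\|\le2e\ell$ on $\Omega_r$.

Let $\rho=(16e\ell^2)^{-1}$. By Theorem \ref{heat},
\[
u(z,\theta)=d^{-2}\log\int_\Gamma\exp\big(zd^2V(e^{i\theta_1}h_1,\dots,e^{i\theta_k}h_k)\big)\,dh,\qquad u(0,\theta)=0,
\]
is well defined and holomorphic for $|z|<\rho$ and $|\operatorname{Im}\theta_j|\le r'$. There $\re u\le e^{1/2}\rho$. The Borel--Carath\'eodory inequality gives $|u|\le8|z|$ for $|z|\le\rho/2$, and in particular for $|z|\le\rho_0$.

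It remains to integrate over the centre. Since $e^{2\pi i/d}I\in SU_d$, the function $u$ has period $2\pi/d$ in each $\theta_j$. Its Fourier expansion in $\theta_j$ thus contains only frequencies divisible by $d$. For real $\theta$, it follows that $u$ differs from its mean in $\theta_j$ by at most
\[
\frac{16|z|}{e^{dr'}-1}\le\frac{128\ell^2|z|}{d^2}.
\]
Let $\bar u$ be the mean of $u$ over all the $\theta_j$. Averaging one variable at a time, we get $d^2|u-\bar u|\le1$ for $|z|\le\rho_0$. Therefore
\[
e^{-d^2\bar u}Z_d(z)=(2\pi)^{-k}\int_{[0,2\pi]^k}e^{d^2(u-\bar u)}d\theta
\]
has positive real part.

Finally $F_d(0)=0$ and $\re F_d\le\rho_0$ on the disc, so Carath\'eodory's coefficient inequality gives the bound on $a_q^d$.
\end{proof}

\subsection{The expansion to all orders}

We continue the coefficients to complex values of $\hbar=1/d$. The tool is a contraction estimate for the Schwinger--Dyson equations, in the spirit of \cite{Ch,GN}.

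\begin{Lem}\label{sd}
There is a function $a_q(\hbar)$, holomorphic in $\hbar^2$ for $|\hbar|\le(20q\ell)^{-1}$ and bounded there by $\Lambda^q$, with $a_q(1/d)=a_q^d$ for $d\geq20q\ell$. It depends on $d$ and $W$ only through the normalized traces of words in $W$.
\end{Lem}

\begin{proof}
Write $\langle T\rangle=E(Te^{zd^2V})/Z_d=\sum_j\phi_j(T)z^j$. If $|T|=0$, then $\langle T\rangle=T$ is a constant of modulus at most $1$. Otherwise fix a word $w$ of $T$ of length $n\geq1$, and rotate it to the form $U_ib$ or $bU_i^{-1}$.

Let $(E_a)$ now be an orthonormal basis of $\mathfrak u_d$ for $-d\Tr(AB)$, so that
\[
\sum_aE_aAE_a=-\tr A,\qquad\sum_a\tr(E_aA)\tr(E_aB)=-d^{-2}\tr(AB).
\]
Replace $\tr w$ by $\tr(E_aw)$, integrate by parts along $U_i\mapsto e^{sE_a}U_i$, and sum over $a$. The marked letter contributes $\pm\langle T\rangle$, and we obtain
\begin{equation}\label{sdeq}
\langle T\rangle=\sum\pm\langle T_1\rangle+\hbar^2\sum\pm\langle T_2\rangle+z\sum_Sc_S\sum\pm\langle T_3\rangle ,
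\end{equation}
with the following terms.
\begin{itemize}
\item Each other occurrence of $U_i^{\pm1}$ in $w$ gives a term $T_1$, in which $\tr w$ is split into two traces. If its exponent is that of the marked letter, their lengths are $p$ and $n-p$, with $1\le p\le n-1$. Otherwise two letters cancel, and the lengths are $p$ and $n-2-p$, with $0\le p\le n-2$. In each case a value of $p$ occurs at most once.
\item Each occurrence in another word $w'$ of $T$ gives a term $T_2$, in which $w$ and a rotation of $w'$ are concatenated in one trace.
\item Each occurrence in a monomial $S$ of $V$ gives a term $T_3$, obtained from $TS$ by the same concatenation.
\end{itemize}

Let $L=q\ell$. Put $v(0)=1$ and $v(n)=(n^{-2}+L^{-1})/100$ for $1\le n\le L$. Give a monomial whose words have lengths $n_1,n_2,\dots$ the weight $\omega(T)=40^{|T|}\prod_iv(n_i)$. The function $v$ is decreasing, $\sum_{n=1}^Lv(n)\le3/100$, and $v(p)\le4v(n)$ for $p\geq n/2$. Consequently
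\[
\sum_{p=1}^{n-1}v(p)v(n-p)\le\tfrac14v(n),\qquad\sum_{p=0}^{n-2}v(p)v(n-2-p)\le400\,v(n).
\]
For $|T|\le L$ this gives $\sum\omega(T_1)\le\frac12\omega(T)$. There are at most $L$ terms $T_2$, each of weight at most $\omega(T)/v(n)\le100L\,\omega(T)$. So $|\hbar|^2\sum\omega(T_2)\le\frac14\omega(T)$ when $|\hbar|\le(20L)^{-1}$. If $|T|\le L-\ell$, we also have $\sum_S|c_S|\sum\omega(T_3)\le\ell\,40^\ell\omega(T)$.

Consider $\phi_j$ as a function on the monomials of length at most $L-j\ell$, with norm $\sup|\phi_j|/\omega$. The coefficient of $z^j$ in \eqref{sdeq}, together with the values at length zero, reads $\phi_j=\mathcal M_\hbar\phi_j+s_j$. Here
\[
\|\mathcal M_\hbar\|\le\tfrac34,\qquad\|s_0\|\le1,\qquad\|s_j\|\le\ell\,40^\ell\|\phi_{j-1}\|\quad(j\geq1).
\]
For each complex $|\hbar|\le(20L)^{-1}$ this system has a unique bounded solution. It is holomorphic in $\hbar^2$ and satisfies $\|\phi_j\|\le4(4\ell\,40^\ell)^j$. The true coefficients are bounded for fixed $d$, so they form the solution at $\hbar=1/d$. The lemma follows from $qa_q^d=\sum_Tc_T\phi_{q-1}(T)$ and $\omega(T)\le40^\ell$ for $|T|\le\ell$.
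\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (ii)]
Write $a_q(\hbar)=\sum_ga_{q,g}\hbar^{2g}$ and $F^{(g)}=\sum_qa_{q,g}z^q$. By Cauchy's inequality $|a_{q,g}|\le\Lambda^q(20q\ell)^{2g}$. With $\xi=40q\ell/d$ we have
\[
\Big|a_q^d-\sum_{g<G}a_{q,g}d^{-2g}\Big|\le3\Lambda^q\xi^{2G}.
\]
For $\xi\le1$ this is a bound on the tail of the series in $\hbar$. For $\xi>1$ we bound the terms separately, using $|a_q^d|\le\Lambda^q$ from (i). Multiply by $|z|^q$, sum over $q$, and use $\sum_{q\geq1}e^{-2q}q^{2G}\le(2G)!$.
\end{proof}

\section{The radius of convergence of the Itzykson--Zuber limit}\label{s4}

From now on $V=\tr(XUYU^*)$, where $X$ and $Y$ are diagonal with entries $x_i,y_j$ in the closed unit disc $\overline{\mathbb D}$. We use the following cumulant formula of \cite[Section 4]{Co}, in its multilinear form (see also \cite{CMSS}). For $d\geq q$,
\begin{equation}\label{cum}
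d^{q-2}C_q\big(\Tr X_1UY_1U^*,\dots,\Tr X_qUY_qU^*\big)=\sum_{\sigma,\tau\in\mathcal S_q}c_d(\sigma,\tau)\langle X\rangle_\sigma\langle Y\rangle_\tau .
\end{equation}
Here $\langle X\rangle_\sigma$ is the product of the normalized traces of the $X_i$ along the cycles of $\sigma$. The coefficient $c_d(\sigma,\tau)$ is a rational function of $d^{-2}$, regular at $d=\infty$.

Expanding $c_d$ in powers of $d^{-2}$ defines series $F^{(g)}$ whose coefficients are polynomials in the moments $\mu_a,\nu_a$ of the two spectral measures. They agree with the series of Theorem \ref{main}, as one sees by replacing $X,Y$ by $X\otimes I_j,Y\otimes I_j$ and letting $j\to\infty$. They make sense for arbitrary probability measures $\mu,\nu$ on $\overline{\mathbb D}$, and $F^{(0)}$ is Collins's limit.

\begin{Thm}\label{radius}
Let $\mu,\nu$ be probability measures on $\overline{\mathbb D}$.
\begin{itemize}
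\item[(i)] The series $F^{(0)}$ converges for $|z|<1/4$, and $|\partial_zF^{(0)}|\le1$ there. In particular $|\lim_dd^{-2}C_q(d^2V)|\le4^{q-1}(q-1)!$.
\item[(ii)] Each $F^{(g)}$ converges for $|z|<1/4$. It is bounded on compact subsets of this disc, uniformly in $\mu,\nu$.
\item[(iii)] For every $\rho>1/4$ there are $\mu,\nu$ supported on $\{-1,1\}$ for which the radius of convergence of $F^{(0)}$ is less than $\rho$.
\end{itemize}
\end{Thm}

Let $\lambda_d$ be the infimum of the moduli of the zeros of $Z_d$, over all $X,Y$ with spectra in $\overline{\mathbb D}$.

\begin{Cor}\label{gap}
One has $\lambda_d\geq1/(16e)$ for all $d$, and $\limsup_d\lambda_d\le1/4$. For $\rho<\liminf_d\lambda_d$ and every $G$,
\[
F_d=\sum_{g<G}d^{-2g}F^{(g)}+O(d^{-2G})
\]
uniformly in $|z|\le\rho$ and in $X,Y$.
\end{Cor}

\begin{proof}
The lower bound is Corollary \ref{izzero}. If $Z_d$ has no zero in $|z|<\rho$, then $|a_q^d|\le2\rho^{1-q}$ as before. For $\rho>1/4$ and spectral measures tending to those of (iii), this can hold only for finitely many $d$.

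For the last assertion, consider the remainder of order $G'$. By (ii) it is bounded on a disc of radius larger than $\rho$, and by Theorem \ref{main} it is $O(d^{-2G'})$ near $0$. By the three circles theorem it is $O(d^{-2\theta G'})$ on $|z|\le\rho$, with $\theta>0$ independent of $G'$. Take $G'\geq G/\theta$ and use (ii) for the terms with $G\le g<G'$.
\end{proof}

The proof of Theorem \ref{radius} has two ingredients: an inequality for bounded holomorphic functions, and a fixed point equation for the limit.

\subsection{An inequality on the unit circle}

Let $f$ be holomorphic on $\{|\zeta|>1\}\cup\{\infty\}$ with $|f|\le1$. Let $\psi$ be holomorphic on $|\zeta|<1$ with $\sup|\psi|<1/2$. Using boundary values and the principal logarithm, define
\begin{equation}\label{defM}
M(f,\psi)=f(\infty)+\frac1{2\pi i}\oint_{|\zeta|=1}\log\big(1+\psi(\zeta)(\zeta-f(\zeta))\big)\,d\zeta .
\end{equation}

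\begin{Lem}\label{key}
One has $|M(f,\psi)|\le1$.
\end{Lem}

\begin{proof}
By dominated convergence we may assume that $\psi$ is holomorphic beyond the unit circle. The contour can then be moved slightly outwards, so $M$ is continuous under locally uniform convergence of $f$. By Carath\'eodory's theorem we may thus assume that $f$ is a finite Blaschke product in $1/\zeta$. In other words $f=\omega P^*/P$, where $|\omega|=1$, the polynomial $P$ is monic of degree $n$ with zeros in $\mathbb D$, and $P^*(\zeta)=\zeta^n\overline{P(1/\bar\zeta)}$.

By Rouch\'e's theorem, $P\,(1+\psi(\zeta-f))=Qh$, where $Q$ is monic of degree $n$ with zeros in $\mathbb D$, and $h$ is holomorphic without zeros on $\overline{\mathbb D}$. Put $a=P/Q$ and $b=(\zeta-f)a$, so that
\[
a+\psi b=h .
\]
The integrand in \eqref{defM} is $\log h-\log a$. If $a=1+a_1/\zeta+\cdots$ at infinity, then $M=f(\infty)-a_1$, and therefore $b=\zeta-M+O(1/\zeta)$.

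Fix $s$ with $|s|=1$. The function $\eta=h/(1+\psi(\zeta-s))=\eta_0+\eta_1\zeta+\cdots$ is holomorphic on $\overline{\mathbb D}$ and satisfies $\eta-a=\psi\,(b-(\zeta-s)\eta)$. On the unit circle we therefore have $4|\eta-a|^2\le|b-(\zeta-s)\eta|^2$. Expand both sides and use $4-|\zeta-c|^2=|\zeta+c|^2$ for $c=s$ and $c=f$. The result is
\begin{equation}\label{pt}
|(\zeta+s)\eta|^2+|(\zeta+f)a|^2\le2\re\Big[\bar\eta\,\big(4a+(\bar s-\zeta^{-1})b\big)\Big].
\end{equation}

We integrate this against normalized arc length. The function $4a+(\bar s-\zeta^{-1})b$ is holomorphic for $1\le|\zeta|<\infty$ and equals $\bar s\zeta+3-\bar sM+O(1/\zeta)$ at infinity. With $\eta'=\eta_0+s\eta_1$, the right side of \eqref{pt} thus has integral
\[
2\re\big[\overline{\eta'}+\bar\eta_0(2-\bar sM)\big]\le|\eta'|^2+1+|\eta_0|^2+|2s-M|^2 .
\]
The first term on the left has integral at least $|\eta_0|^2+|\eta'|^2$. Hence $H=(\zeta+f)a=(\zeta P+\omega P^*)/Q$ satisfies
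\[
\|H\|_2^2\le1+|2s-M|^2 .
\]

On the other hand, $\zeta$ and $\omega Q^*/Q$ are orthonormal in $L^2$ of the circle, since the latter is holomorphic outside the disc, including at infinity. The scalar product of $H$ with $\zeta$ is $1$. Its scalar product with $\omega Q^*/Q$ is the mean of $(\bar\omega\zeta P+P^*)/Q^*$. This function is holomorphic in the disc and equals $1$ at $0$. By Bessel's inequality, $\|H\|_2^2\geq2$.

So $|2s-M|\geq1$ for every unimodular $s$, which means that $|M|\notin(1,3)$. The same holds for $M(f,t\psi)$, $0\le t\le1$. This quantity is continuous in $t$ and equals $f(\infty)$ at $t=0$, so $|M|\le1$.
\end{proof}

\subsection{A fixed point equation}

Let $\langle\cdot\rangle$ denote the mean with weight $e^{zd^2V}/Z_d$, as a power series in $z$, and let $K_{ij}=d\,\langle|U_{ij}|^2\rangle$. Apply \eqref{cum} with $X_1=dE_{ii}$ and $Y_1=dE_{jj}$, where the $E_{ij}$ are the matrix units. Since $\tr(dE_{ii}X^a)=x_i^a$, each coefficient of $K_{ij}$ is, for large $d$, that of a universal series $K(x,y)=1+O(z)$ evaluated at $(x_i,y_j)$. The coefficients of $K$ are polynomials in $x$, $y$ and the moments, and are rational in $\epsilon=d^{-2}$ and regular at $\epsilon=0$. Define
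\[
m(x)=\int yK(x,y)\,d\nu(y),\qquad\tilde m(y)=\int xK(x,y)\,d\mu(x).
\]
We have $\int K\,d\mu=\int K\,d\nu=1$. Writing $m=\sum_g\epsilon^gm_g$, and similarly for other series, we also have
\begin{equation}\label{Fm}
\partial_zF^{(g)}=\int x\,m_g(x)\,d\mu(x).
\end{equation}

Put
\[
G_\mu(\zeta)=\int\frac{d\mu(x)}{\zeta-x},\qquad f_\mu=\zeta-\frac1{G_\mu},\qquad\mathcal D_x=\sum_{a\geq1}ax^{a-1}\frac{\partial}{\partial\mu_a}.
\]
For $|\zeta|>1$ one has $\re(\zeta G_\mu)>1/2$, that is $|f_\mu/\zeta|<1$. By the Schwarz lemma $|f_\mu|\le1$. Moreover $f_\mu(\infty)=\mu_1$.

\begin{Lem}\label{fixed}
Let $\psi_y(x)=z(m(x)-y)+\epsilon\,\mathcal D_x\log K(x,y)$. As a power series in $z$ whose coefficients are Laurent series in $1/x$,
\begin{equation}\label{wh}
\log\big(1+\psi_y(x)(x-f_\mu(x))\big)=-\log K(x,y)+\frac{\tilde m(y)-\mu_1}{x}+O(x^{-2}).
\end{equation}
The same holds with the roles of $X$ and $Y$ exchanged. In particular, coefficientwise in $z$,
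\begin{equation}\label{fp}
\tilde m_0(y)=M\big(f_\mu,z(m_0-y)\big),\qquad m_0(x)=M\big(f_\nu,z(\tilde m_0-x)\big).
\end{equation}
\end{Lem}

Equations \eqref{fp} are a contour integral form of the functional inverse relation of Matytsin and Zinn-Justin \cite{Ma,ZJ}. We derive them directly.

\begin{proof}
Let $N=UYU^*$ and $\Pi=UE_{jj}U^*$, so that $\Pi N=y_j\Pi$ and $\Pi_{ii}=|U_{ij}|^2$. For $l\neq i$, integration by parts in the direction $U\mapsto e^{sE_{il}}U$ gives
\[
zd\,(x_i-x_l)\langle\Pi_{il}N_{li}\rangle=\langle\Pi_{ii}-\Pi_{ll}\rangle .
\]
Differentiation gives $\partial_{x_i}\langle\Pi_{ii}\rangle=zd\,(\langle\Pi_{ii}N_{ii}\rangle-m(x_i)\langle\Pi_{ii}\rangle)$. Since $\sum_l\Pi_{il}N_{li}=y_j\Pi_{ii}$, we obtain a Dunkl-type equation:
\[
z(m(x_i)-y_j)K_{ij}+\frac1d\partial_{x_i}K_{ij}+\frac1d\sum_{l\neq i}\frac{K_{ij}-K_{lj}}{x_i-x_l}=0 .
\]
Now $\partial_{x_i}=\partial_x+d^{-1}\mathcal D_x$ on $K$, and $\partial_xK$ supplies the missing term $l=i$. Thus
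\[
\int\frac{K(x,y)-K(x',y)}{x-x'}\,d\mu(x')+\psi_y(x)K(x,y)=0
\]
at $(x_i,y_j)$. For large $d$, the variables $x_1,y_1$ and any fixed finite set of moments are algebraically independent, so this is an identity of series. It can be rewritten as
\[
(G_\mu+\psi_y)K=\int\frac{K(x',y)}{x-x'}\,d\mu(x')=\frac1x+\frac{\tilde m(y)}{x^2}+\cdots .
\]
Divide by $G_\mu=x^{-1}+\mu_1x^{-2}+\cdots$ and take logarithms to get \eqref{wh}. The coefficient of $x^{-1}$ at $\epsilon=0$ gives \eqref{fp}.
\end{proof}

\subsection{Proof of Theorem \ref{radius}}

\begin{proof}[Proof of (i)]
Let $\Phi$ be the map that sends $(m_0,\tilde m_0)$ to the right sides of \eqref{fp}. Take a pair of holomorphic functions on $\{|z|<1/4\}\times\mathbb D$, bounded by $1$. The second arguments of $M$ are then bounded by $2|z|<1/2$. By Lemma \ref{key}, the image under $\Phi$ is another such pair.

Iterate $\Phi$ starting from $(0,0)$. Because of the factor $z$ in \eqref{fp}, the $j$-th iterate agrees with $(m_0,\tilde m_0)$ modulo $z^j$. By Montel's theorem, $m_0$ is the Taylor series of a holomorphic function on $\{|z|<1/4\}\times\mathbb D$, bounded by $1$. The functions $\int x\,m_0(tx)\,d\mu(x)$, $t<1$, are thus bounded by $1$. By \eqref{Fm} they converge coefficientwise to $\partial_zF^{(0)}$ as $t\to1$, which proves (i).
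\end{proof}

\begin{proof}[Proof of (ii)]
Fix $\rho<1/4$ and $R>1$ with $4\rho R^2<1$. For $1<r<R$, let $\mathcal B_r$ and $\mathcal F_r$ be the Banach spaces of bounded holomorphic functions on $|\zeta|<r$ and on $\{|\zeta|>r\}\cup\{\infty\}$. We treat $\mathbf f=(f_\mu,f_\nu)\in\mathcal F_r^2$ as a free parameter, which determines the moments. The pairs coming from probability measures on $\overline{\mathbb D}$ form a compact set $\mathcal K$.

Define $\Phi$ with the contour $|\zeta|=r$. For $|z|\le\rho$ and $\mathbf f\in\mathcal K$, Lemma \ref{key}, rescaled to this circle, shows that $\Phi$ maps the ball of radius $R$ of $\mathcal B_r^2$ into the closed ball of radius $r$. For $\mathbf f$ close to $\mathcal K$, it maps it into the ball of radius $(R+r)/2$.

By the Earle--Hamilton theorem \cite{EH}, a holomorphic map of a ball of a Banach space into a strictly smaller concentric ball has a unique fixed point, at which its derivative has spectral radius less than $1$. So $1-\Phi'$ is invertible at the fixed point of $\Phi$, and this fixed point depends holomorphically on $(z,\mathbf f)$.

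We prove by induction on $g$ that, for some $r\in(1,R)$, the series $m_g$, $\tilde m_g$ and $(\log K)_g$ define bounded holomorphic functions for $|z|<\rho$, $|x|,|y|<r$ and $\mathbf f$ in a neighbourhood of $\mathcal K$ in $\mathcal F_r^2$. This property persists when $r$ decreases.

For $g=0$ we have just treated $m_0$ and $\tilde m_0$. By \eqref{wh}, $-\log K$ is the part with nonnegative powers of $x$ of the left side. It is therefore given by a Cauchy integral, which is bounded on any smaller disc.

Assume the claim for all orders less than $g$. The operator $\mathcal D_x$ is the derivative with respect to $f_\mu$ in the direction $(\zeta-f_\mu)^2/(\zeta-x)^2$, which belongs to $\mathcal F_r$ when $|x|<r$. So $\mathcal D_x(\log K)_{g'}$, $g'<g$, is bounded and holomorphic after decreasing $r$ and the neighbourhood. The same holds with $X$ and $Y$ exchanged. The coefficient of $\epsilon^gx^{-1}$ in \eqref{wh}, with its counterpart, then reads
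\[
(1-\Phi')(m_g,\tilde m_g)=S_g ,
\]
where $S_g$ is a contour integral of terms of lower order. We solve this in $\mathcal B_r^2$. The solution has the correct Taylor series, since $\Phi'=O(z)$ makes the formal solution unique. Then $(\log K)_g$ is again a Cauchy integral, and the induction is complete.

Statement (ii) now follows from \eqref{Fm}.
\end{proof}

\begin{proof}[Proof of (iii)]
Take $\nu=(\delta_{-1}+\delta_1)/2$ and $\mu=(1-p)\delta_{-1}+p\delta_1$. By \eqref{cum}, the coefficient $A_q(p)$ of $z^q$ in $F^{(0)}$ is a polynomial in $p$ of degree at most $q$.

Collins proved in \cite[Section 4]{Co} that when $X$ is a rank one projector, $d\,a_q^d$ tends to $\kappa_q(\nu)/q$, where $\kappa_q$ is the free cumulant. Write our matrix as $2P-I$, with $P$ a projector and $p=\tr P$. Taking $p=1/d$ in \eqref{cum} then gives $A_q'(0)=2^q\kappa_q(\nu)/q$. For our $\nu$, the number $|\kappa_{2j}|$ is the Catalan number of index $j-1$. Therefore
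\[
\limsup_q|A_q'(0)|^{1/q}=4 .
\]

Suppose that the radius of convergence is at least $\rho>1/4$ for every $p\in[0,1]$, and take $1/4<\rho'<\rho$. The polynomials $\rho'^{\,q}A_q$ are then pointwise bounded on $[0,1]$. Leja's polynomial lemma \cite{Le} states that if polynomials $P_q$ of degree at most $q$ are pointwise bounded on a segment, then for each $\delta>0$ they satisfy $|P_q|\le C(1+\delta)^q$ on a fixed complex neighbourhood of it. Cauchy's inequality now gives $\limsup_q|A_q'(0)|^{1/q}\le1/\rho'<4$, a contradiction.
\end{proof}

\subsection{The rank one case}

In rank one, the sharp zero-free disc follows from a classical convolution theorem. Guionnet and Ma\"\i da \cite{GM} obtained the limit below for Hermitian $Y$, when $z$ is real or is complex and small.

\begin{Prop}\label{rankone}
Let $X$ be a rank one projector and let the spectrum of $Y$ lie in $\overline{\mathbb D}$. Then $Z_d(z)\neq0$ for $|z|<1/2$ and all $d$. If the spectral measure of $Y$ tends to $\nu$, then $dF_d(z)\to\sum_q\kappa_q(\nu)z^q/q$ locally uniformly on this disc. The radius $1/2$ is optimal.
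\end{Prop}

\begin{proof}
Let $\mathcal C_d$ be the class of holomorphic functions $\phi$ on $\mathbb D$, without zeros, such that $\phi(0)=1$ and $\re(\zeta\phi'/\phi)>-d/2$. Write $(d)_q=d(d+1)\cdots(d+q-1)$. Suffridge's theorem on starlike functions of order $1-d/2$ (\cite{Su}, see also \cite{Ru}) states that if $\sum\alpha_q\zeta^q$ and $\sum\beta_q\zeta^q$ belong to $\mathcal C_d$, then so does $\sum\frac{q!}{(d)_q}\alpha_q\beta_q\zeta^q$.

Apply it to $e^{d\zeta/2}$ and $\prod_j(1-y_j\zeta)^{-1}=\sum h_q(y)\zeta^q$. Since $E\,(UYU^*)_{11}^q=q!\,h_q(y)/(d)_q$, we get $Z_d(\zeta/2)\in\mathcal C_d$. Thus $Z_d$ has no zero for $|z|<1/2$, and $\re(z\,dF_d'(z))>-1/2$ there. The functions $dF_d$ form a normal family, and Collins's rank one theorem identifies the limit.

For $\nu=(\delta_{-1}+\delta_1)/2$ the limiting series has radius $1/2$. Absence of zeros on a larger disc, together with $\re(dF_d)\le|z|$ replaced by the weaker bound $\re (dF_d)\le 2|z|$, would force a larger radius by Carath\'eodory's inequality.
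\end{proof}

\section{Conclusion}

Collins's convergence theorem holds uniformly on a disc for every potential with bounded constant matrices. By Corollary \ref{gap} it does not extend to all compact subsets of $\mathbb C$; this can also be seen from the explicit zeros given in \cite{GGN}. For the IZ integral, the disc on which the limiting series converges for all spectra in $\overline{\mathbb D}$ is exactly $|z|<1/4$.

One question is left open: does $\lambda_d$ tend to $1/4$? We have proved only
\[
\frac1{16e}\le\liminf_d\lambda_d\le\limsup_d\lambda_d\le\frac14 .
\]
Proposition \ref{rankone} gives the zero-free disc $|z|<1/4$ for $X=\operatorname{diag}(1,-1,\dots,-1)$ and every $Y$. By Corollary \ref{gap}, a positive answer would extend the expansion to all orders to the whole disc $|z|<1/4$.

\end{document}
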